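# Potential theory and aging for the Glauber dynamics of random $k$-SAT.

Claude

*Autonomous unpublished manuscript*

**Abstract:** We prove that the Metropolis and heat-bath dynamics of random $k$-SAT, started from a uniform assignment, age according to Bouchaud's trap model. The clause length $k$ is large but fixed, so that the energies are correlated and the mean degree stays bounded. On all but a vanishing proportion of the exponential time scales in a given compact part of the natural range, the overlap correlation function is asymptotically a generalized arcsine law. Its index is explicit up to an error that vanishes as $k\to\infty$. The proof combines potential theory on the hypercube with an integration by parts formula obtained from small trees inside the formula.

## 1. Introduction

### 1.1. Motivation.

Write $\mathcal S_N=\{-1,+1\}^N$, let $d(x,y)$ be the Hamming distance, and let $R(x,y)=1-2d(x,y)/N$ be the overlap. A random clause is an ordered $k$-tuple of independent uniform literals. We identify it with the set $Q\subset\mathcal S_N$ of assignments that violate it. Given $c>0$, the formula $F$ consists of a Poisson number, of mean $c2^kN$, of independent clauses. Its law is $\mathbb P$. Let $H(x)$ be the number of clauses violated by $x$, and for $\beta>0$ set
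$$\pi(x)=\exp\beta\big(cN+N^{2/3}-H(x)\big).$$
The dynamics $\sigma(\cdot)$ jumps from $x$ to a neighbor $y$ at rate $\omega_{xy}/\pi(x)$, where
$$\omega_{xy}=\pi(x)\wedge\pi(y)\quad\text{(Metropolis)}\qquad\text{or}\qquad \omega_{xy}=\frac{\pi(x)\pi(y)}{\pi(x)+\pi(y)}\quad\text{(heat-bath)}.$$
We write $P_F$ for its law, given $F$, when $\sigma(0)$ is uniform.

Bouchaud's picture [Bo, BD] is that, on time scales exponential in $N$, a mean-field glass moves between effectively independent traps whose lifetimes have a power law tail. Its two-time correlations are then given by the arcsine law of a stable subordinator. The potential theory of Ben Arous and Gayrard [BG], which is our starting point, was developed for deriving this picture from a microscopic dynamics. It shows that simple random walk enters suitable sparse subsets of $\mathcal S_N$ at a uniform point, after an exponential time.

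Estimates of this kind apply to random hopping dynamics, which are time changes of simple random walk. For these, aging was proved in the Random Energy Model (REM) [BBG1, BBG2, BC], in $p$-spin models [BBC, BoG], and recently in the planar Gaussian free field [CLMS]. For Metropolis dynamics the trajectory itself depends on the disorder. Černý and Wassmer [CW] obtained a stable clock process for the REM, and Gayrard [G] proved the arcsine law. Both proofs use the independence of the energies. For correlated Hamiltonians the question has been studied numerically (see e.g. [SC]), but we know of no published proof of activated aging for Metropolis or heat-bath dynamics. For random $k$-SAT at the densities considered here, earlier work describes the clustering of solutions [ACO] and the failure of certain algorithms [CHH, BH].

**The difficulties.** The trap model asks that lifetimes be regularly varying, and that leaving a deep trap should not lead quickly into another. Neither property can be read off exponential-order estimates. The energies are integers, which could make the law of the lifetimes log-periodic. Moreover the clauses that determine the depth of a trap also determine the paths leading to it, so conditioning does not separate the two.

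We do not attempt to compute hitting probabilities. Instead we study how capacities and Green functions respond when clauses are added. Certain finite trees act as weak clauses of arbitrary length. A linear combination of them changes the depth of a trap while leaving its surroundings almost unchanged. Since the law of $F$ is stable under such additions, the mass of the traps at time scale $t$ must vary locally like $t^{-\alpha}$. The mutual energy of distinct traps must then vary like $t^{-2\alpha}$, and this forces it to be negligible.

### 1.2. Statement of the results.

For $0<\gamma<c\beta$ put
$$v(\gamma)=c-\frac{\gamma}{\beta},\qquad \alpha(\gamma)=\frac1\beta\log\frac{c}{v(\gamma)},\qquad I(v)=c-v+v\log\frac vc .$$
Let $\gamma_*$ be the supremum of the $\gamma$ for which $\alpha(\gamma)<1$ and $I(v(\gamma))<\log2$. These are the natural restrictions. A stable subordinator has index below one, and the expected number of assignments of energy $vN$ is about $2^Ne^{-NI(v)}$.

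Fix a nondegenerate compact interval $J\subset(0,\gamma_*)$. Under $\mathbf P$, the formula has law $\mathbb P$ and $\gamma$ is independent and uniform on $J$. Throughout, $t=e^{\gamma N}$.

Given $0<t_1<\dots<t_l$, a partition $\mathcal P$ of $\{1,\dots,l\}$ and $\eta\in(0,\frac12)$, let $A(\mathcal P)$ be the following event:

- $R(\sigma(t_it),\sigma(t_jt))\ge1-\eta$ whenever $i,j$ are in the same class;
- $|R(\sigma(t_it),\sigma(t_jt))|\le\eta$ otherwise.

Let $p_\alpha(\mathcal P)$ be the probability that the gaps in the range of an $\alpha$-stable subordinator induce the partition $\mathcal P$ on $t_1,\dots,t_l$.

**Theorem 1.1.** *For all $c,\beta,J,\eta$ there is $k_0$ such that the following holds for each fixed $k\ge k_0$ and for both dynamics. There are numbers $\alpha_N=\alpha_N(F,\gamma)\in(0,1)$ such that, as $N\to\infty$:*

*(i) $\mathbf P(|\alpha_N-\alpha(\gamma)|\le\eta)\to1$;*

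*(ii) for all $t_1,\dots,t_l$ and $\mathcal P$, $\;P_F(A(\mathcal P))-p_{\alpha_N}(\mathcal P)\to0$ in $\mathbf P$-probability;*

*(iii) $P_F\big(|H(\sigma(t))/N-v(\gamma)|\le\eta\big)\to1$ in $\mathbf P$-probability.*

The arcsine law for subordinators [Be] gives the following.

**Corollary 1.2 (Aging).** *For $k\ge k_0$, every $\theta>0$ and every $R_0\in(\eta,1-\eta)$,*
$$P_F\Big(R\big(\sigma(t),\sigma((1+\theta)t)\big)\ge R_0\Big)-\frac{\sin\pi\alpha_N}{\pi}\int_0^{1/(1+\theta)}z^{\alpha_N-1}(1-z)^{-\alpha_N}\,dz\longrightarrow0$$
*in $\mathbf P$-probability.*

**Remark:** The error in Corollary 1.2 vanishes at fixed $k$. Only the identification of $\alpha_N$ with $\alpha(\gamma)$ is approximate. The underlying clock process converges to a stable subordinator (Proposition 6.1). Satisfiable and unsatisfiable densities are both covered.

**Remark:** The index $\alpha_N$ is defined through capacities in (2.2). We do not prove that it has a deterministic limit at fixed $k$. We also do not remove the exceptional set of exponents $\gamma$, whose Lebesgue measure tends to zero in probability.

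Chapter 2 sets up the electrical network and describes the traps. Chapter 3 proves the integration by parts formula. Chapter 4 derives the regular variation of the lifetimes. Chapter 5 shows that distinct traps decouple and computes the Laplace transform of an excursion. Theorem 1.1 is proved in Chapter 6. The estimates on the landscape are proved in Appendix A1.

## 2. The network and its traps.

**Notation and conventions.** Let $\gamma_0=\frac12\min J$ and $J'=[\gamma_0,\max J]$. Let $J''\subset(0,\gamma_*)$ be a compact interval containing $J'$ in its interior. Set $\alpha_0=\min_{J''}\alpha\wedge(1-\alpha)$ and $b=\min J''/(2\beta)$. It suffices to treat $\eta\le\alpha_0/10$. We choose constants
$$\eta\gg\rho\gg\varepsilon_1\gg\varepsilon\gg\delta\gg1/k,$$
each small enough in terms of $c,\beta,J$ and its predecessors. In particular $\rho\le1/400$, and Hamming balls $B(x,3\delta N)$ have at most $e^{\varepsilon N}$ points. Unless stated otherwise, $C$ depends only on $c,\beta,J$, and $o(1)$ refers to $N\to\infty$.

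For a random clause $Q$ we have $\mathbb P(x\in Q)=2^{-k}$ and
$$\mathbb P(y\in Q\mid x\in Q)=K(x,y):=(1-d(x,y)/N)^k .$$
A pair $x,y$ is *near* if $d(x,y)\le\delta N$, and *far* otherwise. Far pairs satisfy $K\le q:=(1-\delta)^k\le\rho^2$. We put $r=\rho N/k$.

Following [CW], let $\nu=\pi\wedge1$, and let $\bar\nu$ be its normalization. Give the edges of the cube the conductances $\omega$. Join each $x$ to an extra vertex by a *ground edge* of conductance $\kappa\nu(x)$, where $\kappa=e^{-2\varepsilon N}$. (For capacities in metastability see [BEGK], and for weak killing of this kind see [BiG].) All functions vanish at the extra vertex.

Let $\mathcal E(f,g)=\sum_e\omega_e\nabla_ef\,\nabla_eg$ be the Dirichlet form, with $\mathcal E(f)=\mathcal E(f,f)$, and let $(\xi,f)=\sum_x\xi(x)f(x)$. The Green function is defined by $\mathcal E(G\xi,f)=(\xi,f)$. It is symmetric and nonnegative, and $\kappa G\nu=1$. The *energy* of a charge $\xi$ is $\|\xi\|^2=(\xi,G\xi)$. Set
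$$\operatorname{cap}(x)=1/G(x,x),\qquad h_x=\operatorname{cap}(x)\,G(x,\cdot).$$
Then $0\le h_x\le1$, and $h_x$ minimizes $\mathcal E(f)$ subject to $f(x)=1$, with minimum $\operatorname{cap}(x)$.

With $s=1/t$, define
$$\tau(x)=\frac{\pi(B(x,4r))}{\operatorname{cap}(x)},\qquad\lambda=\frac1{1+s\tau},\qquad\mu=s\pi\lambda,\qquad\Psi=(\mu,1),\qquad M=\|\mu\|^2. \tag{2.1}$$
One should think of $\tau(x)$ as the lifetime of the trap around $x$. Note that $\mu\le\operatorname{cap}\wedge\, s\pi$. Let $\langle\cdot\rangle$ be the average under $\mu/\Psi$, and let $\partial=s\,\frac{d}{ds}=-N^{-1}\frac{d}{d\gamma}$. Then $\partial\mu=\lambda\mu$, and we define
$$\alpha_N=\partial\log\Psi=\langle\lambda\rangle. \tag{2.2}$$

Call $w$ *regular* if $H(w)\le(c-b)N$ and
$$\big|cN-H(y)-K(w,y)(cN-H(w))\big|\le\varepsilon_1N\quad\text{for all }y\in B(w,3\delta N). \tag{2.3}$$
Put $Y(x)=1\wedge s\pi(x)$, $\;Y=\sum_xY(x)$ and $S=\log2-I(v(\gamma))$.

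**Proposition 2.1.** *There are events $\Omega_N$, with $\mathbb P(\Omega_N)\to1$, on which the following holds for all $\gamma\in J''$.*

*(i) There are at most $2c2^kN$ clauses, and each variable occurs in at most $\log N$ of them. The number of isolated variables is $(e^{-ck2^k}+o(1))N$. Moreover $\nu=1$ on a fraction $1-o(1)$ of $\mathcal S_N$.*

*(ii) $\sum_x\nu(x)(f(x)-\bar\nu(f))^2\le e^{\varepsilon N}\mathcal E(f)$ for all $f$.*

*(iii) $\kappa\nu(x)\le\operatorname{cap}(x)\le e^{\varepsilon N}$ for all $x$.*

*(iv) $|\log Y-SN|\le\varepsilon N$. The points that are not regular, or have $|H/N-v(\gamma)|>\varepsilon_1$, contribute at most $e^{-20\varepsilon N}Y$ to $Y$.*

*(v) $\sum_{|R(x,y)|>\eta/2}Y(x)Y(y)\le e^{-20\varepsilon N}Y^2$.*

Estimates for a fixed formula are henceforth made on $\Omega_N$, and are uniform in $F\in\Omega_N$ and $\gamma\in J''$.

Choose a maximal set of regular points at mutual distances greater than $3\delta N$. The balls $B_w=B(w,2r)$ around these points are the *traps*, and $\mathcal T$ is their union. Points of different traps are far.

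If two regular points are within distance $3\delta N$, applying (2.3) in both directions gives $1-K\le\varepsilon_1/b$, so their distance is at most $r$. Hence every regular point lies in one of the balls $B(w,r)$. We call $x$ *exceptional* if it lies in none of them, or if $|H(x)/N-v(\gamma)|>\varepsilon_1$.

**Lemma 2.2.** *Let $B_w$ be a trap and $x,x'\in B_w$.*

*(i) $\pi(B(w,6r)\setminus B(w,r))\le e^{-\varepsilon_1N}\pi(w)$.*

*(ii) For every $z\in\mathcal S_N$, the cube edges having an endpoint $y$ with $K(x,y)\ge\rho$ contribute at most $e^{-\varepsilon_1N}\operatorname{cap}(z)$ to $\mathcal E(h_z)$.*

*(iii) $G(x,x')=(1+o(1))/\operatorname{cap}(w)$ and $\tau(x)=(1+o(1))\pi(B_w)/\operatorname{cap}(w)$.*

**Proof:** Outside $B(w,r)$ we have $K(w,\cdot)\le1-\rho/2$, so (i) follows from (2.3).

The endpoints of the edges in (ii) satisfy $K(w,\cdot)\ge\rho/2$. These edges therefore have conductance at least $e^{\beta\rho bN/4}$, and there are at most $Ne^{\varepsilon N}$ of them. The current of $h_z$ through any edge is at most the total current $\operatorname{cap}(z)\le e^{\varepsilon N}$. This proves (ii).

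It also shows that $h_x=1-o(1)$ on $B_w$. Together with (i) and the symmetry of $G$, this gives (iii). ⋄

**Lemma 2.3.** *We have*
$$e^{(S-5\varepsilon)N}\le\Psi\le e^{(S+2\varepsilon)N},\qquad G\mu\le e^{3\varepsilon N}, \tag{2.4}$$
$$\sum_{x\text{ exceptional}}\operatorname{cap}(x)\wedge s\pi(x)\le e^{-15\varepsilon N}\Psi,\qquad\sum_{|R(x,y)|>\eta/2}\mu(x)\mu(y)=o(\Psi^2), \tag{2.5}$$
$$\sum_{\rm near}\frac{\mu(x)\mu(y)}{\operatorname{cap}(x)}=(\mu,1-\lambda)+o(\Psi),\qquad\sum_{\rm near}\mu(x)\mu(y)\Big|G(x,y)-\frac1{\operatorname{cap}(x)}\Big|=o(\Psi). \tag{2.6}$$
*For any charge $\xi$, the ground edges contribute to $\mathcal E(G\xi)$ at most*
$$e^{-\varepsilon N}\|\xi\|^2+\frac{(\xi,1)^2}{\kappa(\nu,1)}. \tag{2.7}$$

**Proof:** We have $\operatorname{cap}(x)\wedge s\pi(x)\le e^{\varepsilon N}Y(x)\le e^{\varepsilon N}\nu(x)$. By Lemma 2.2,
$$\mu(B_w)=(1+o(1))\Big(\frac1{\operatorname{cap}(w)}+\frac1{s\pi(B_w)}\Big)^{-1}\ge\frac\kappa3\max_{B_w}Y(\cdot). \tag{2.8}$$
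Thus $\Psi\ge e^{-3\varepsilon N}Y/4$, and (2.4) and (2.5) follow from Proposition 2.1.

Since $\mu\le\operatorname{cap}$, pairs with $y$ exceptional contribute $o(\Psi)$ to (2.6). The remaining $y$ lie in traps. Points $x$ near such a $y$ have $H(x)\le(c+\varepsilon_1)N$, by (2.3). Among these $x$:

- those with $\pi(x)<1$ have $\mu(x)/\operatorname{cap}(x)\le s/\kappa$, and contribute $o(\Psi)$;
- the exceptional ones with $\pi(x)\ge1$ have $\operatorname{cap}(x)\ge\kappa$, and contribute $o(\Psi)$ by (2.5).

The other pairs lie in a common trap, where Lemma 2.2 (iii) applies. This proves (2.6).

Finally, (2.7) follows from Proposition 2.1 (ii) and the identity $\kappa(\nu,G\xi)=(\xi,1)$. ⋄

By the same bounds, exceptional points contribute $o(\Psi)$ to all the masses, energies and sums over near pairs considered below. We discard them when convenient.

## 3. An integration by parts formula.

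This chapter constructs a function $a$ which acts, under the averages of interest, as the logarithmic derivative $\lambda$. The idea of deducing exponential statistics from stability under small perturbations comes from the equilibrium theory [AC, GG, RA].

Let $a$ be a real function on $\mathcal S_N$. For a Lipschitz function $\varphi$ with $|\varphi|\le2$, put
$$X_\varphi=\langle\varphi(a)(a-\lambda)\rangle .$$
When $0\le\varphi\le1$ and $L\ge1$, put also
$$\tilde\mu=\varphi(a)\mu,\qquad G^\circ(x,y)=G(x,y)-\frac{\mathbb 1\{x,y\text{ near}\}}{\operatorname{cap}(x)},\qquad P=(\tilde\mu,G^\circ\tilde\mu),\qquad\Delta=\Psi+P+\frac ML .$$
By (2.6), $P$ equals the sum of $\tilde\mu(x)\tilde\mu(y)G(x,y)$ over far pairs, up to $o(\Psi)$. It is the mutual energy of distinct traps.

**Proposition 3.1.** *Let $L\ge1$ and $\varsigma>0$. There is a function $a=a_F$, independent of $\gamma$ and bounded uniformly in $N$ and $F$, such that for every $\varphi$ as above*
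$$\big|\mathbb E\,\mathbb 1_{\Omega_N}\Gamma X_\varphi\big|\le\varsigma+o(1)\qquad\text{for }\Gamma=1\text{ and for }\Gamma=\frac{X_\varphi}{1+\langle|a|\rangle}, \tag{3.1}$$
$$\big|\mathbb E\,\mathbb 1_{\Omega_N}\Gamma\,\big((a-\lambda)\tilde\mu,G^\circ\tilde\mu\big)\big|\le\varsigma+o(1)\qquad\text{for }\Gamma=\frac{\Delta-P}{\Delta^2}. \tag{3.2}$$
*The errors are uniform in $\gamma\in J''$ and in $\varphi$ of bounded Lipschitz constant.*

We work with the corresponding *weights*
$$W(x)=\Gamma\,\varphi(a(x))\mu(x)/\Psi\qquad\text{and}\qquad W(x)=\Gamma\,\tilde\mu(x)\,G^\circ\tilde\mu(x).$$

To *perturb the network by* $g:\mathcal S_N\to\mathbb C$ means to multiply $\pi$ by $1+g$, and the conductance of each cube edge $e$ by $1+g(e)$. Here $g(e)$ is the mean of $g$ over the endpoints of $e$. The ground edges and the function $a$ are kept fixed. We write $D_g$ for the derivative at $0$ in the direction $g$.

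For $\|g\|_\infty\le\frac12$, the Neumann series shows that $(\xi,G\xi')$ is analytic in $g$ and changes by at most $2\|g\|_\infty\|\xi\|\|\xi'\|$. For small $g$, therefore, $\operatorname{cap}$, $\tau$ and $\mu$ change by factors $1+O(\|g\|_\infty)$, while $M$ and $P$ change by $O(\|g\|_\infty)(M+\Psi)$. Consequently, for any set $Q$,
$$W(Q)\text{ is analytic and bounded by }C_L\text{ on }\{\|g\|_\infty\le1/C_L\}, \tag{3.3}$$
where $C_L$ does not depend on $a$.

### 3.1. Trees that act as long clauses.

Fix $n\ge1$ and $n'\ge1$, and let $\ell=kn$. A *probe* is the following tree formula. It has main clauses numbered $1,\dots,\ell$. The $i$-th one contains:

- one *leaf* literal;
- a literal of each of two *link* variables $y_{i-1},y_i$;
- a *damping* variable $z_i$;
- $k-4$ private variables.

Each $z_i$ occurs in $n'$ more clauses, whose other variables are private. We fix the positions of all literals, and their signs are positive with two exceptions. The leaf literals are arbitrary. For $0<i<\ell$, the second occurrence of $y_i$ has an arbitrary sign $\chi_i$. Put $\chi=\prod\chi_i$, and let $Q$ be the subcube on which all leaf literals are false. Variables other than the leaves are *auxiliary*.

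Average the Boltzmann factor of the probe over the private and damping variables. The result is a constant times $\prod_i(1-\iota A_i)$, where $A_i$ indicates that the leaf and link literals of clause $i$ are false, and
$$\iota=(1-e^{-\beta})2^{4-k}\frac{\iota_0^{n'}}{1+\iota_0^{n'}},\qquad\iota_0=1-(1-e^{-\beta})2^{1-k}.$$
Thus $\iota>0$ can be made arbitrarily small. Averaging over the links as well leaves a constant times $1+g$, where
$$g=\sum_{\emptyset\ne U\subset\{1,\dots,\ell\}}\Big(-\frac\iota4\Big)^{|U|}\prod_{i\in U}\mathbb 1\{\text{leaf }i\text{ false}\}\prod_{i,\,i+1\in U}(1+\chi_i). \tag{3.4}$$

A *copy* of the probe in $F$ is a labelled occurrence, on distinct variables, whose auxiliary variables appear in no other clause. A copy can be explored from any of its auxiliary variables, through variables of bounded degree. This has three consequences. There are $O(N)$ copies. Adding a clause creates or destroys $O(1)$ of them. On $\Omega_N$, each variable belongs to $O(\log N)$ of them. In this section constants may depend on $k$, $L$ and the probes.

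For a copy $j$, let $Q_j,\chi^{(j)},g_j$ be as above, and let $F_j$ be $F$ with the copy removed. Assume that $a_F$ is bounded, does not depend on the isolated variables of $F$, and changes by $O(1/N)$ when a clause is added. Let $W_j$ be the weight computed with $a_{F_j}$, in the network of $F_j$ perturbed by $g_j$. The next lemma says that the auxiliary variables can be integrated out of dynamical quantities too.

**Lemma 3.2.** *For all but $o(N)$ copies $j$, we have $W(Q_j)-W_j(Q_j)=o(1)$.*

**Proof:** A *fibre* is a set on which only the auxiliary variables of $j$ vary. Weights do not change when $\pi$ and all conductances are multiplied by a constant. We may thus normalize the second network, whose quantities carry a hat, so that $\hat\pi$ is the fibre average of $\pi$. The two networks are comparable up to constant factors.

Write $\mathcal E=\mathcal E_j+\mathcal E_b$, where $\mathcal E_j$ collects the ground edges and the edges that flip a variable of $j$. We claim that if $\xi$ and $\hat\xi$ have the same sum on each fibre, then
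$$\mathcal E(G\xi-\hat G\hat\xi)\le C\varpi^2,\qquad\varpi^2:=\mathcal E_j(G\xi)+\sum_x\frac{\xi(x)^2+\hat\xi(x)^2}{\pi(x)}. \tag{3.5}$$

Let $u=G\xi$, let $u_1$ be its $\pi$-weighted fibre average, and let $u_2=u-u_1$. The Poincaré inequality on a fibre gives $(\pi,u_2^2)\le C\varpi^2$, whence $\mathcal E_j(u_2)\le C\varpi^2$. Edges of $\mathcal E_b$ join fibres on which the probe has the same Boltzmann factor. So for $f$ constant on fibres,
$$\mathcal E_b(u_2,f)=0,\qquad\hat{\mathcal E}_b(u_1,f)=\mathcal E_b(u,f).$$
The first identity gives $\mathcal E_b(u_2)=(\xi,u_2)-\mathcal E_j(u,u_2)\le C\varpi^2$. The second gives $|\hat{\mathcal E}(u_1,f)-(\xi,f)|\le C\varpi\,\mathcal E(f)^{1/2}$.

Let $\xi'$ be the uniform fibre average of $\xi$. Then $\hat G\xi'$ is constant on fibres, and the choice $f=u_1-\hat G\xi'$ yields $\mathcal E(f)\le C\varpi^2$. Finally $\hat\xi-\xi'$ has zero fibre sums, so the same Poincaré inequality bounds its energy by $C\varpi^2$. This proves (3.5).

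Take $\xi=\hat\xi=\mathbb 1_{\{x\}}$ with $x\in\mathcal T$. Since $\operatorname{cap}(x)=o(\pi(x))$, we get
$$\widehat{\operatorname{cap}}(x)=(1+O(e_j(x)))\operatorname{cap}(x),\qquad e_j(x)=\big(\mathcal E_j(h_x)/\operatorname{cap}(x)\big)^{1/2}+o(1).$$
Each cube edge belongs to $O(\log N)$ of the forms $\mathcal E_j$, and the ground edges are controlled by (2.7). Summing over $j$, we see that all but $o(N)$ copies satisfy
$$(e_j\mu,1)=o(\Psi),\qquad(e_j\mu,G\mu)=o(M),\qquad\mathcal E_j(G\tilde\mu)=o(M+\Psi).$$

Fix such a copy. On the fibres meeting $B(w,r)$, both $\tau$ and $\hat\tau$ equal $(1+O(e_j))\tau(w)$, by Lemma 2.2. Define two charges, equal to $s\pi/(1+s\tau(w))$ and $s\hat\pi/(1+s\tau(w))$ on these fibres for each trap $B_w$, and equal to zero elsewhere. They differ from $\mu$ and $\hat\mu$ by charges of total variation $o(\Psi)$ and energy $o(M+\Psi)$.

These two charges have equal fibre sums. This remains true after multiplication by $\mathbb 1_{Q_j}$ or by a function of $a_{F_j}$. Their squares, divided by $\pi$, sum to $O(s\Psi)$. Hence:

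- the single sums entering $W(Q_j)$ and $W_j(Q_j)$ agree up to $o(\Psi)$;
- so do the sums over near pairs, which factor over each trap;
- by (3.5), the terms involving the Green function agree up to $o(M+\Psi)$.

Since $\Delta\ge(M+\Psi)/2L$, the lemma follows. ⋄

**Lemma 3.3.** *Let $p(z)=\sum_{n\ge1}b_nz^n$ be a polynomial and put $g_x=p(K(x,\cdot))$. For any $\varsigma>0$ there is a bounded function $a=a_F$, independent of $\gamma$, such that for each of the weights*
$$\Big|\mathbb E\,\mathbb 1_{\Omega_N}\sum_x\big(a(x)W(x)-D_{g_x}W(x)\big)\Big|\le\varsigma+o(1).$$

**Proof:** We use Mecke's formula [LP, Chapter 4]. It states that the expectation of a sum over tuples of distinct points of a Poisson process equals the integral, against the product intensity, of the expected summand with these points added.

Each ordered clause has intensity $cN^{1-k}$. A probe with $m'$ clauses has $m'(k-1)+1$ variables. When it is added to $F$, it forms a copy exactly if its auxiliary variables are isolated in $F$. For $F\in\Omega_N$, the total intensity of such placements is therefore $(c_n+o(1))N$, for some constant $c_n>0$. Under this intensity the $\chi_i$ are uniform, and the leaf literals are independent and uniform up to $o(1)$ in total variation. Define
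$$a=\sum_nb_na_n,\qquad a_n(x)=\frac{(-8/\iota)^\ell}{c_nN}\sum_j\chi^{(j)}\mathbb 1_{Q_j}(x),$$
where $j$ runs over the copies of the probe with $\ell=kn$. This $a$ has the properties assumed in Lemma 3.2.

The expected number of copies for which $F$ or $F_j$ lies outside $\Omega_N$ is $o(N)$. By Lemma 3.2, (3.3) and Mecke's formula,
$$\mathbb E\,\mathbb 1_{\Omega_N}\sum_xa_n(x)W(x)=(-8/\iota)^\ell\;\mathbb E\,\mathbb 1_{\Omega_N}\,\mathrm E_{Q,\chi}\big[\chi\,W^g(Q)\big]+o(1).$$
Here $W^g$ is the weight of $F$ perturbed by (3.4), and $\mathrm E_{Q,\chi}$ averages over independent uniform leaves and signs.

Expand $W^g(Q)$ in powers of $\iota$, with $a$ fixed. A term of order $i$ in $g$ involves sets $U_1,\dots,U_i$. It survives the average against $\chi$ only if each of the $\ell-1$ pairs of consecutive indices lies in one of these sets. This forces $\sum|U_{i'}|\ge\ell-1+i$. So the only surviving term of order at most $\iota^\ell$ has $i=1$ and $U_1=\{1,\dots,\ell\}$. By (3.3),
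$$(-8/\iota)^\ell\,\mathrm E_\chi\big[\chi W^g(Q)\big]=2^\ell D_{\mathbb 1_Q}W(Q)+O(\iota),$$
with a constant depending only on $\ell$ and $L$. Since $2^\ell\,\mathrm E_Q[\mathbb 1_Q(x)\mathbb 1_Q(y)]=K(x,y)^n$, it remains to take $\iota$ small. ⋄

### 3.2. Changing the depth of one trap.

Let $p(z)$ be the probability that a Binomial$(2m,z)$ variable exceeds $m$, and let $\zeta=25^{-m}$. On $[0,1]$,
$$p(z)\le(4z)^m,\qquad1-p(z)\le(4(1-z))^m,\qquad\sum_n|b_n|z^n\le(8z)^m. \tag{3.6}$$
In particular $g_x\ge1-\zeta$ on $B(x,4r)$, and $g_x\le\zeta$ wherever $K(x,\cdot)\le\rho$. The main point is that these perturbations hardly affect the Green function.

**Lemma 3.4.** $\;\big|\sum_x\tilde\mu(x)\,(D_{g_x}G)\tilde\mu(x)\big|\le\big(C(8/25)^{m/2}+o(1)\big)(M+\Psi)$.

**Proof:** Let $z_x=\tilde\mu(x)/\operatorname{cap}(x)$, so that $u:=G\tilde\mu=\sum_xz_xh_x$. The sum to be bounded is
$$-\sum_e\omega_eX_e\nabla_eu,\qquad X_e=\sum_xz_x\,g_x(e)\nabla_eh_x,$$
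where $e$ runs over the cube edges. Since $\mathcal E(u)\le M$, it is enough to bound $\sum\omega_eX_e^2$. Let $\vartheta=\zeta8^{-m}$. Split $X=X'+X''$ according to $h_x=h_x\wedge\vartheta+(h_x-\vartheta)_+$.

*The term $X'$.* The function $h_x\wedge\vartheta$ is superharmonic. It is therefore the potential of a nonnegative charge, whose mass is $\kappa(\nu,h_x\wedge\vartheta)\le\operatorname{cap}(x)$. Hence
$$0\le\mathcal E(h_x\wedge\vartheta,h_y\wedge\vartheta)\le\min\big\{\vartheta\operatorname{cap}(y),\ \operatorname{cap}(x)\operatorname{cap}(y)G(x,y)\big\}.$$
By the last line of the previous proof, $K^n$ is the Gram matrix of a family of unit vectors. If $g_x$ is replaced by $K(x,\cdot)^n$, the Cauchy–Schwarz inequality thus bounds $\sum\omega_eX_e'^2$ by
$$\sum_{x,y}z_xz_yK(x,y)^n\,\mathcal E(h_x\wedge\vartheta,h_y\wedge\vartheta)\le q^nM+2\vartheta\Psi .$$
Here we used the second bound for far pairs, and the first bound with (2.6) for near pairs. Summing over $n$ with (3.6),
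$$\Big(\sum\omega_eX_e'^2\Big)^{1/2}\le(8\sqrt q)^m\sqrt M+8^m\sqrt{2\vartheta\Psi}.$$

*The term $X''$.* Let $u_e$ be the sum of $u$ over the endpoints of $e$. A point $x$ contributes to $X_e''$ only if $h_x\ge\vartheta$ at an endpoint. The $z_x$ of such points sum to at most $u_e/\vartheta$. Therefore
$$\sum_e\omega_eX_e''^2\le\frac1\vartheta\sum_xz_x\sum_e\omega_eu_e\,g_x(e)^2(\nabla_eh_x)^2 .$$
Summing over all edges, we have
$$\sum_e\omega_eu_e(\nabla_eh_x)^2=2\mathcal E(uh_x,h_x)-\mathcal E(u,h_x^2)\le2\operatorname{cap}(x)u(x).$$
The edges of Lemma 2.2 (ii) contribute $o(\Psi)$ in total, because $u\le e^{3\varepsilon N}$. On the other edges $g_x\le\zeta$. Hence $\sum\omega_eX_e''^2\le2\zeta^2M/\vartheta+o(\Psi)$.

Since $64^m\vartheta=\zeta^2/\vartheta=(8/25)^m$, the lemma is proved. ⋄

**Proof of Proposition 3.1:** By Lemma 3.3 it suffices to show that
$$\sum_xD_{g_x}W(x)=\sum_x\lambda(x)W(x)+O_L\big((8/25)^{m/2}\big)+o(1),$$
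and then to take $m$ large. Write $W(x)=\Gamma'V(x)$, where $\Gamma'=\Gamma/\Psi$ for the first weight and $\Gamma'=\Gamma$ for the second.

Differentiating $\Gamma'$ gives $D_{\bar g}\Gamma'$, where $\bar g=\sum_xV(x)g_x$. We have $\|\bar g\|_\infty\le\zeta\sum|V|+e^{C\varepsilon N}$, the last term coming from near points. By (2.4) this last term is $o(\Psi)$. Cauchy's estimate, as in (3.3), gives $D_{\bar g}\Gamma'=O_L(\zeta)+o(1)$.

Now let $x\in\mathcal T$. For every $y$, Lemma 2.2 (ii) gives
$$0\le D_{g_x}\log\operatorname{cap}(y)=\frac1{\operatorname{cap}(y)}\sum_e\omega_eg_x(e)(\nabla_eh_y)^2\le\zeta+o(1).$$
Up to errors $O(\zeta)+o(1)$, we therefore have $D_{g_x}\log\mu(x)=\lambda(x)$, and $D_{g_x}\log\mu(y)=0$ for $y$ far from $x$. This settles the first weight.

For the second weight, the remaining terms are as follows. Differentiating $\tilde\mu(y)$ contributes $(O(\zeta)+o(1))M$ over far pairs, and $o(\Psi)$ over near pairs by (2.6). Differentiating $1/\operatorname{cap}(x)$ contributes $(O(\zeta)+o(1))\Psi$. The derivative of $G$ is bounded by Lemma 3.4. ⋄

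## 4. The depth of the traps.

In this chapter and in Section 5.1 we take $\gamma$ uniform on $J'$, and keep the notation $\mathbf P,\mathbf E$. Convergence in probability on $J'$ implies it on $J$. Multiplying $s$ by a constant changes the law of $\gamma$ by $O(1/N)$.

**Proposition 4.1.** *The following holds in $\mathbf P$-probability.*

*(i) $\langle|a-\alpha_N|\rangle\to0$ as $N\to\infty$ and then $\varsigma\to0$, for any $L$.*

*(ii) For each $z>0$, $\;\Psi(zs)/\Psi(s)-z^{\alpha_N}\to0$.*

*(iii) $\mathbb 1\{|\alpha_N-\alpha(\gamma)|>\eta\}\to0$.*

### 4.1. Regular variation.

**Proof of Proposition 4.1 (i) and (ii):** Expectations in this proof are restricted to $\Omega_N$. Apply (3.1) with $\Gamma=1$ and with $\varphi$ the truncation to $[-1,1]$. This gives $\mathbf E\langle|a|\rangle\le4$ for $\varsigma\le1$ and large $N$. The second choice of $\Gamma$ and the Cauchy–Schwarz inequality then give, for every $\varphi$,
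$$\mathbf E|X_\varphi|\le\sqrt{5\varsigma}+o(1).$$
In particular $X_1=\langle a\rangle-\alpha_N$ is small.

Let now $\varphi$ be the truncation to $[-1,2]$. Since $\partial\mu=\lambda\mu$,
$$\partial\langle\varphi(a)\rangle=\big\langle(a-\langle a\rangle)(\varphi(a)-\varphi(\langle a\rangle))\big\rangle-X_\varphi+\langle\varphi(a)\rangle X_1 .$$
The left side has average $O(1/N)$ over $\gamma$. The first term on the right is nonnegative, so it tends to zero in mean. When $|X_1|\le\frac12$, its integrand is at least $|a-\langle a\rangle|\,(|a-\langle a\rangle|\wedge\frac12)$. This proves (i).

The function $a$ does not depend on $s$, and the measures $\mu/\Psi$ at $s$ and at $zs$ have bounded densities with respect to each other. So (i) implies $\alpha_N(zs)-\alpha_N(s)\to0$. Integrating (2.2) gives (ii). ⋄

### 4.2. Adding one clause.

Let $Q$ be an independent random clause. Quantities for $F+Q$ carry the index $Q$. Quantities at $s'=e^\beta s$, that is at $\gamma-\beta/N$, carry a prime.

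**Lemma 4.2.** *With constants independent of $\rho$ and $k$, and for $N$ large,*
$$2^k\,\mathrm E_Q\frac{\mu'_Q(Q)}{\Psi'_Q}=\frac\Psi{\Psi'}+O(\rho). \tag{4.1}$$
*If $M\ge\Psi/\rho^2$, then also*
$$2^k\,\mathrm E_Q\frac{(\mathbb 1_Q\mu'_Q,G_Q\mu_Q)}{(\mu'_Q,G_Q\mu_Q)}=\frac M{(\mu',G\mu)}+O(\rho). \tag{4.2}$$

**Proof:** The clause multiplies $\pi$ by $e^{-\beta}$ on $Q$. It multiplies the conductances of the edges touching $Q$ by factors in $[e^{-\beta},1]$, and changes nothing else. So $\mu_Q,\mu'_Q,\mu'$ are all comparable to $\mu$, and the denominators in (4.2) are comparable to $M$.

By Thomson's principle, the relative change of $\operatorname{cap}(x)$ is at most $C$ times the share of $\mathcal E(h_x)$ carried by the edges touching $Q$. This share has mean at most $2^{1-k}$. For $x\in\mathcal T$, its conditional mean given $x\in Q$ is $O(\rho)$, by Lemma 2.2 (ii) and (2.7). Given $x\in Q$, each point of $B(x,4r)$ lies in $Q$ with probability at least $1-4\rho$. Hence
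$$\mathrm E_Q|\mu_Q-\mu|\le C2^{-k}\mu,\qquad\mathrm E_Q\,\mathbb 1_Q|\mu'_Q-\mu|\le C\rho2^{-k}\mu\ \text{ on }\mathcal T. \tag{4.3}$$
The first bound holds with primes as well.

By (4.3), the numerator in (4.1) has mean $2^{-k}(1+O(\rho))\Psi$. Its second moment is at most $C2^{-k}(\mu,K\mu)\le C\rho^22^{-k}\Psi^2$. Also $\mathrm E_Q(\Psi'_Q-\Psi')^2\le C2^{-k}\Psi^2$. The Cauchy–Schwarz inequality allows us to replace $\Psi_Q'$ by $\Psi'$, and (4.1) follows.

For (4.2) let $u=G\mu$ and $u_Q=G_Q\mu_Q$. By (4.3) and the positivity of $G$, $\;\mathrm E_Q\|\mu_Q-\mu\|^2\le C2^{-k}M$, and likewise with primes. The identity
$$\mathcal E_Q(u_Q-u,f)=(\mu_Q-\mu,f)+(\mathcal E-\mathcal E_Q)(u,f)$$
then gives $\mathrm E_Q\,\mathcal E(u_Q-u)\le C2^{-k}M$. Moreover, by (2.6),
$$\mathrm E_Q\|\mathbb 1_Q\mu\|^2\le2^{-k}(qM+2\Psi)\le3\rho^22^{-k}M .$$
The numerator in (4.2) equals
$$(\mathbb 1_Q\mu,u)+(\mathbb 1_Q(\mu'_Q-\mu),u)+(\mathbb 1_Q\mu'_Q,u_Q-u).$$
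It thus has mean $2^{-k}(1+O(\rho))M$. Its second moment is at most $C\rho^22^{-k}M^2$. The denominator differs from $(\mu',u)$ by a quantity of second moment at most $C2^{-k}M^2$. We conclude as before. ⋄

For any probability vector $W=W(F)$ on $\mathcal S_N$ and any $\Gamma(F)\in[0,1]$, Mecke's formula reads
$$\mathbb E\big[\Gamma\,(W,H)/N\big]=c\,2^k\,\mathbb E\,\mathrm E_Q\big[\Gamma_Q\,W_Q(Q)\big]. \tag{4.4}$$
The complement of $\Omega_N$ contributes $o(1)$ to both sides.

**Proof of Proposition 4.1 (iii):** Let $A_L=L^{-1}\log(\Psi(e^Ls)/\Psi(s))$. By (ii), both $A_L-\alpha_N$ and $\Psi/\Psi'-e^{-\beta A_L}$ tend to zero in probability.

Let $\Gamma$ be a Lipschitz function of $A_L-\alpha(\gamma)$, equal to $0$ below $\eta/3$ and to $1$ above $2\eta/3$. Then $|\Gamma_Q-\Gamma|\le C/(\eta L)$. Take $W=\mu'/\Psi'$. By (2.5), $(W,H)/N=v(\gamma)+O(\varepsilon_1)$, and we recall that $v(\gamma)=ce^{-\beta\alpha(\gamma)}$. So (4.4) and (4.1) give
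$$\big|\mathbf E\,\Gamma\,(e^{-\beta\alpha(\gamma)}-e^{-\beta A_L})\big|\le C\rho\,\mathbf E\Gamma+C_k/L+o(1).$$
The left side is at least $\eta\,\mathbf E\Gamma/C$. Since $\rho\ll\eta$, we get $\mathbf E\Gamma\le C_k/L+o(1)$. Letting $L\to\infty$ bounds $\alpha_N$ from above. The lower bound is symmetric. ⋄

## 5. Laplace transforms.

Mark the trajectory at rate $\kappa\nu(x)/\pi(x)$ when it is at $x$. The marks do not influence $\sigma$. Let $0=T_0<T_1<\cdots$ be their times. The pieces of trajectory between them are the *excursions*. Put
$$\Phi(s)=\kappa\sum_x\nu(x)\,E_x\big[1-e^{-sT_1}\big].$$

**Theorem 5.1.** *For $\gamma$ uniform on $J$, $\;\Phi/\Psi\to1$ in $\mathbf P$-probability.*

The proof amounts to showing that the mutual energy of distinct traps is negligible. We first bound it by a multiple of $\Psi$.

### 5.1. An a priori bound on the energy.

**Lemma 5.2.** *For $\gamma$ uniform on $J$, the ratio $M/\Psi$ is tight.*

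**Proof:** Let $\gamma$ be uniform on $J'$, and set
$$z(\gamma)=\log\frac M\Psi-\Big(3\varepsilon N-\frac{\alpha_0}4(\gamma-\gamma_0)N\Big)_+ .$$
The second term vanishes on $J$. By (2.4), $z\le0$ for $\gamma\le\gamma_0$. Let $f$ be convex and equal to zero on $(-\infty,L]$, with $f'$ linear on $[L,2L]$ and equal to $1$ afterwards. Put $\Gamma=f'(z)$. Then $|\Gamma_Q-\Gamma|\le C/L$. For $L$ large, $\Gamma>0$ implies $M\ge\Psi/\rho^2$.

Apply (4.4) to $W=\mu'\,G\mu/(\mu',G\mu)$. When $\Gamma>0$, (2.4) and (2.5) give $(W,H)/N\le v(\gamma)+2\varepsilon_1$. With $X=M/(\mu',G\mu)$, (4.2) yields, for each $\gamma$,
$$\mathbb E\,\Gamma X\le(e^{-\beta\alpha(\gamma)}+C\rho)\,\mathbb E\Gamma+C_k/L+o(1).$$
We combine this with three facts:

- $M/M'\le X^2$, by the Cauchy–Schwarz inequality;
- $\log X\le-\beta\alpha(\gamma)+e^{\beta\alpha(\gamma)}X-1$;
- $\log(\Psi'/\Psi)\le\beta(\alpha(\gamma)+2\eta)$ with probability tending to one, by Proposition 4.1, and $\log(\Psi'/\Psi)\le\beta$ always.

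Writing $z'=z(\gamma-\beta/N)$, we obtain
$$\mathbf E\,\Gamma(z-z')\le\mathbf E\,\Gamma\Big(2\log X+\log\frac{\Psi'}\Psi+\frac{\alpha_0\beta}4\Big)\le-\frac{\alpha_0\beta}4\,\mathbf E\Gamma+\frac{C_k}L+o(1).$$

By convexity $\Gamma(z-z')\ge f(z)-f(z')$. The right side is bounded. On $\Omega_N$ its integral over $J'$ is nonnegative, since $f(z)=0$ for $\gamma\le\gamma_0$. Hence $\mathbf P(z\ge2L)\le\mathbf E\Gamma\le C_k/L+o(1)$. ⋄

### 5.2. Decoupling of the traps.

From now on $\gamma$ is uniform on $J$. In the definition of $\tilde\mu$, let $\varphi$ be equal to $0$ below $0.7\alpha(\gamma)$, equal to $1$ above $0.8\alpha(\gamma)$, and linear in between.

**Lemma 5.3.** *As $N\to\infty$, then $\varsigma\to0$, then $L\to\infty$, we have $(\tilde\mu,1)/\Psi\to1$ and $P/\Psi\to0$ in $\mathbf P$-probability.*

**Proof:** The first assertion follows from Proposition 4.1 (i) and (iii). For the second, restrict expectations to $\Omega_N$ and let $\Gamma=(\Delta-P)/\Delta^2$. Then
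$$\partial\frac P\Delta=\Gamma\,\partial P-\frac{P\,(\alpha_N\Psi+\partial M/L)}{\Delta^2}. \tag{5.1}$$
Since $P/\Delta$ is bounded, the left side has mean $O(1/N)$.

By (2.6), $\partial P=2(\lambda\tilde\mu,G^\circ\tilde\mu)+o(M+\Psi)$. The dependence of $\varphi$ on $\gamma$ is absorbed in the error. By (3.2) we may replace $\lambda$ by $a$ in $\mathbf E\,\Gamma\partial P$. Since $G\ge0$, and $a\ge0.7\alpha(\gamma)$ on the support of $\tilde\mu$,
$$\mathbf E\,\Gamma\partial P\ge1.4\,\mathbf E\,\alpha(\gamma)\Gamma P-2\varsigma-o(1).$$
Next, $\Psi\le\Delta-P$ and $0\le\partial M\le2M$. Also $\alpha_N\le1.1\alpha(\gamma)$ with probability tending to one. So (5.1) gives
$$0.3\,\alpha_0\,\mathbf E\,\Gamma P\le2\,\mathbf E\Big(1\wedge\frac M{L\Psi}\Big)+2\varsigma+o(1).$$
By Lemma 5.2 the right side tends to zero. Finally $P\ge-o(\Psi)$, and $\Gamma\ge1/(C_{L_0}\Psi)$ on the event $M\le L_0\Psi$. Using Lemma 5.2 once more completes the proof. ⋄

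**Proof of Theorem 5.1:** For $A\subset\mathcal S_N$, define $\Phi_A$ like $\Phi$, with $T_1$ replaced by the time $T^A$ spent in $A$ before $T_1$. By the Feynman–Kac formula, $f(x)=E_x[1-e^{-sT^A}]$ satisfies $f=G\xi$, where $\xi=s\pi(1-f)\mathbb 1_A$. Thus $\Phi_A=(\xi,1)$. The equation for $\xi$ is the Euler equation of a concave problem, and
$$\Phi_A=\max_{\operatorname{supp}\xi\subset A}\Big\{2(\xi,1)-\|\xi\|^2-\sum_x\frac{\xi(x)^2}{s\pi(x)}\Big\}, \tag{5.2}$$
with a nonnegative maximizer.

It follows that $\Phi_{\{x\}}\le\operatorname{cap}(x)\wedge s\pi(x)$. By Lemma 2.2 (iii) and (2.8), it also follows that $\Phi_{B_w}\le(1+o(1))\mu(B_w)$. Subadditivity of $1-e^{-z}$ and (2.5) give
$$\Phi\le\sum_w\Phi_{B_w}+\sum_{x\notin\mathcal T}\Phi_{\{x\}}\le(1+o(1))\Psi. \tag{5.3}$$

Conversely, take $\xi=\tilde\mu$ in (5.2), with $A=\mathcal S_N$. By (2.6), $\|\tilde\mu\|^2\le P+(\mu,1-\lambda)+o(\Psi)$. Moreover $\sum\mu^2/(s\pi)=(\mu,\lambda)$. So
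$$\Phi\ge2(\tilde\mu,1)-\Psi-P-o(\Psi).$$
As $\Phi/\Psi$ depends on neither $\varsigma$ nor $L$, Lemma 5.3 concludes the proof. ⋄

## 6. Back to the dynamics.

Consider a deterministic sequence $F_N\in\Omega_N$, $\gamma_N\in J$ such that, for some $\alpha\in(0,1)$ and all rational $z>0$,
$$\Psi(zs)/\Psi(s)\to z^\alpha,\qquad\Phi(zs)/\Psi(zs)\to1. \tag{6.1}$$
By Proposition 2.1 (i), we may start the chain from $\bar\nu$. Put $n=\kappa(\nu,1)/\Phi$. By (2.4), $n$ is exponentially large.

**Proposition 6.1.** *Assume (6.1). Then $(T_{\lfloor un\rfloor}/t)_{u\ge0}$ converges in law, for the Skorokhod $J_1$ topology, to the subordinator with Laplace exponent $z^\alpha$. Moreover $P_F(A(\mathcal P))\to p_\alpha(\mathcal P)$, and $P_F(|H(\sigma(t))/N-v(\gamma_N)|\le\eta)\to1$.*

**Proof:** *Step 1: the clock.* The positions at the marks form a chain with kernel $\kappa G(x,y)\nu(y)$. It is reversible for $\bar\nu$. By Proposition 2.1 (ii), its nontrivial eigenvalues lie in $[0,e^{-\varepsilon N}]$. After $N$ steps its law is thus within $e^{-\varepsilon N^2+O(N)}$ of $\bar\nu$, from any starting point.

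Let $Z_i=1-e^{-s(T_i-T_{i-1})}$ and $f(x)=E_xZ_1$. Then $EZ_i=1/n$. In the notation preceding (5.2), $\mathcal E(f)=(\xi,f)\le\Phi$. By reversibility and (2.7), for $i\ne j$,
$$E\,Z_iZ_j\le\bar\nu(f^2)\le e^{-\varepsilon N}/n+1/n^2. \tag{6.2}$$

Cut the first $O(n)$ excursions into blocks of $N^2$ excursions, separated by gaps of $N$ excursions. The blocks can be coupled with independent ones, with probability tending to one. The gaps last a total time $o(t)$, since their $Z_i$ sum to $O(1/N)$ in mean.

By (6.1), and by (6.2) applied at $zs$, the duration $T$ of a block satisfies
$$1-Ee^{-zsT}=(1+o(1))N^2z^\alpha/n.$$
By (6.2) again, with probability tending to one all but $o(t)$ of each block is spent in a single excursion. The convergence of the clock now follows from the limit theorem for independent triangular arrays.

A fixed positive time is almost surely outside the closed range of the subordinator. So each $t_it$ lies in an excursion of length of order $t$. The partition of these times by excursions has limiting law $p_\alpha$.

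*Step 2: one trap per excursion.* Divide the duration of an excursion into *parts*: the times spent in each trap, and at each point outside $\mathcal T$. By (5.3) and (6.1), the nonnegative variable
$$\sum_{\rm parts}\big(1-e^{-s\cdot\text{part}}\big)-Z_1$$
has mean $o(1/n)$. If the parts are split into two groups with totals $T'$ and $T''$, this variable is at least $(1-e^{-sT'})(1-e^{-sT''})$. Hence, with probability tending to one, each of the first $O(n)$ excursions spends all but $o(t)$ of its time in a single part.

By (2.5), the points outside $\mathcal T$ and the traps made only of exceptional points account for a total time $o(t)$. So each excursion of length of order $t$ has a *dominant trap*. On this trap $|H/N-v(\gamma_N)|\le\eta$, by (2.3).

For fixed $\varepsilon'>0$, an excursion spends time $\varepsilon't$ in $B_w$ with probability at most $C_{\varepsilon'}\mu(B_w)/(n\Psi)$. Distinct long excursions lie in independent blocks. By the second bound in (2.5), points of their dominant traps have $|R|\le\eta$, with probability tending to one. Two points of the same trap have $R\ge1-\eta$.

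*Step 3: fixed times.* It remains to show that, for fixed $t_1>0$, the point $\sigma(t_1t)$ lies in the dominant trap of its excursion. Step 2 gives this only on average over $t_1$.

Let $p_u$ be the density of $\sigma(u)$ with respect to $\pi$. By reversibility, the mean rate of marks at time $2u$ is $\kappa(\nu,1)\|p_u\|_{L^2(\pi)}^2$, and it is nonincreasing in $u$. By Step 1, from any starting point, $O(n)$ excursions last longer than $t$ with probability at least $\frac12$. The mean number of marks up to time $O(t)$ is therefore $O(n)$. For $u$ of order $t$ this gives
$$\|p_u\|^2_{L^2(\pi)}=O(1/(t\Phi)).$$

For $t_1<t_2$ and $L\ge1$, set
$$\Theta(t_1,t_2)=\sum_{w:\ s\tau(w)\le L}P_F\big(\sigma(t_1t)\in B_w,\ \sigma(t_2t)\in B_w\big).$$
The traps in this sum have total $\pi$-mass $O(Lt\Psi)$. By the spectral theorem, the time derivative of the semigroup at time $u$ has norm at most $1/u$ on $L^2(\pi)$. The Cauchy–Schwarz inequality now shows that $\Theta$ is Lipschitz on compact subsets of $\{0<t_1<t_2\}$, with constant $O(\sqrt L)$ uniformly in $N$.

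The other traps have total $\mu$-mass at most $(2+o(1))\Psi(s/L)=(2+o(1))L^{-\alpha}\Psi$. Let $\Theta_0(t_1,t_2)$ be the probability that the range of the subordinator misses $[t_1,t_2]$. By Steps 1 and 2, on average over any small square, $\Theta\ge\Theta_0$ up to an error that vanishes as $N\to\infty$ and then $L\to\infty$. By equicontinuity the same holds at every point.

Fix $t_1$, and take $t_2$ uniform in $[t_1+\varepsilon',t_1+2\varepsilon']$. As $N\to\infty$ and then $\varepsilon'\to0$, the following events all have probability tending to one:

- $\sigma(t_1t)$ and $\sigma(t_2t)$ lie in the same trap;
- the two times lie in the same excursion;
- $\sigma(t_2t)$ lies in the dominant trap of this excursion.

This proves the claim, and the proposition. ⋄

**Proof of Theorem 1.1:** Assertion (i) is Proposition 4.1 (iii). By Proposition 4.1, Theorem 5.1 and a diagonal argument, there are events of $\mathbf P$-probability tending to one with the following property. Every sequence $(F_N,\gamma_N)$ chosen in them has a subsequence along which $\alpha_N$ converges to some $\alpha\in(0,1)$ and (6.1) holds. Since $p_\alpha$ is continuous in $\alpha$, Proposition 6.1 gives (ii) and (iii). ⋄

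## 7. Appendix A1

We prove Proposition 2.1. Below, $\varepsilon'=\varepsilon/(10\beta)$ and $c'>0$ depends only on $c,\beta,J$. Assertion (i) consists of standard Poisson estimates. Its last part holds because $H(x)$ is Poisson with mean $cN$.

**Proof of (ii):** We use canonical paths, as in [FIKP, CW]. Flip each coordinate of $x$ independently with probability $z\le\frac12$. With high probability at most $\log N$ clauses repeat a variable. The mean energy of the resulting point is then at most
$$(1-z)^kH(x)+\sum z^i(1-z)^{k-i}+\log N,$$
where the sum is over the clauses having $i\ge1$ true literals at $x$.

This sum is compound Poisson, with mean $cN(1-(1-z)^k)$ and jumps at most $1/k$. By Bernstein's inequality it exceeds its mean by $\varepsilon'N$ with probability at most $e^{-c'k\varepsilon'^2N}$. For $k$ large we may take a union bound over all $x$ and all $z=j/2N$.

Now resample the coordinates of $x$ one at a time, in a uniform order. The $j$-th point of this path has the above law with $z=j/2N$, conditioned on an event of probability at least $1/(N+1)$. Call the path *good* if $H\le H(x)\vee cN+3\varepsilon'N$ along it. Since degrees are at most $\log N$, the bounded differences inequality shows that the path is good with probability at least $\frac34$. Its edges then have conductance at least $\frac12\nu(x)e^{-3\beta\varepsilon'N}$.

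The endpoint $x_*$ is uniform. Let $A(x)$ be the expectation of $(f(x)-f(x_*))^2$ on good paths. Coupling the endpoints of two paths gives $(f(x)-f(y))^2\le4(A(x)+A(y))$. By symmetry, the probabilities that the paths from the various $x$ use a given edge sum to at most $2$. Hence
$$\sum_x\nu(x)A(x)\le4Ne^{3\beta\varepsilon'N}\mathcal E(f),$$
which implies (ii). ⋄

**Proof of (iii):** The lower bound is the conductance of the ground edge at $x$. For the upper bound we use a forbidden configuration argument, in the spirit of [GS]. We show that no path in $U=\{H\le(c-\varepsilon')N\}$ travels a distance $\delta N$.

Let $m=\lceil\varepsilon'^{-3}\rceil$. Such a path would contain $m$ points of a ball of radius $\delta N$, at mutual distances at least $\delta N/2m$. The numbers of clauses violated by exactly one of these points are independent Poisson variables. For $k$ large, their means are at least $(c-\varepsilon'/2)N$. So the $m$ points all lie in $U$ with probability at most $e^{-c'm\varepsilon'^2N}$. There are at most $2^N|B(x,\delta N)|^m$ choices of points. As $\delta\ll\varepsilon$, the union bound tends to zero.

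Use as test function the indicator of the component of $x$ in $U$ if $x\in U$, and the indicator of $x$ otherwise. This gives $\operatorname{cap}(x)\le|B(x,\delta N)|\,e^{\beta\varepsilon'N+o(N)}\le e^{\varepsilon N}$. ⋄

**Proof of (iv) and (v):** All the failure probabilities below are exponentially small. It is therefore enough to fix $\gamma$ in a grid of mesh $1/N$. Write $\alpha=\alpha(\gamma)$, $v=v(\gamma)$ and $I=I(v)$.

*Upper bounds.* We have $Y(x)\le(s\pi(x))^\alpha e^{-\alpha_0|\log s\pi(x)|}$. The Poisson generating function gives
$$\mathbb E(s\pi(x))^\alpha=e^{-NI+o(N)},\qquad\mathbb E(s\pi(x))^\alpha(s\pi(y))^\alpha\le e^{-2NI+cNK(x,y)+o(N)}.$$
Hence $\mathbb EY\le e^{SN+o(N)}$. The points with $|H/N-v|>\varepsilon_1/2$ contribute at most $e^{(S-c'\varepsilon_1)N}$ in mean.

Given $H(w)=j\le cN$, the energy $H(y)$ is the sum of independent Binomial$(j,K)$ and Poisson$(cN(1-K))$ variables, where $K=K(w,y)$. So (2.3) fails with conditional probability at most $e^{-c'\varepsilon_1^2N}$. This bounds the contribution of the points that are not regular.

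At most $2\cdot4^Ne^{-\eta^2N/8}$ pairs have $|R|>\eta/2$. The far ones have $K\le q$, and the near ones contribute at most $e^{\varepsilon N}Y$ to the sum in (v).

By Markov's inequality, (iv) and (v) now follow once we know that $Y\ge e^{(S-\varepsilon)N}$.

*Lower bound.* We combine the second moment method with concentration, as in [ACO]. Condition on the number of clauses $m'=(c2^k+o(1))N$. Let $j=\lfloor vN\rfloor$, and let $X\le Y$ be the number of points with $H=j$. Then $\mathbb EX=e^{(S+O(2^{-k})+o(1))N}$.

Tilt the binomial law of $H(x)$ by $(1-z)^H$, with $z\in(0,1)$ chosen so that its mean becomes $j$. The tilted law gives mass at least $1/(m'+1)$ to $j$. Therefore
$$\frac{\mathbb P(H(x)=H(y)=j)}{\mathbb P(H(x)=j)^2}\le(m'+1)^2\Big(1+\frac{z^24^{-k}((1+R)^k-1)}{(1-z2^{-k})^2}\Big)^{m'}\le e^{CN2^{-k}((1+R)^k-1)_++o(N)}.$$
A fraction at most $e^{-NR^2/2}$ of the pairs has overlap $R$. For $R\le1-2\delta$ and $k$ large,
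$$C2^{-k}((1+R)^k-1)_+-R^2/2\le C'k^24^{-k},$$
as one checks separately on $R\le1/k$, on $[1/k,\frac12]$ and on $R\ge\frac12$. Near pairs contribute at most $e^{\varepsilon N}\mathbb EX\le(\mathbb EX)^2$ to $\mathbb EX^2$. By the Paley–Zygmund inequality,
$$\mathbb P\big(\log Y\ge(S-\varepsilon/2)N\big)\ge e^{-C'k^24^{-k}N-o(N)}.$$

Replacing one clause changes $\log Y$ by at most $\beta$. So $\log Y$ deviates from its mean by $\varepsilon N/8$ with probability at most $2e^{-c'\varepsilon^22^{-k}N}$. For $k$ large this is smaller than the previous probability. Hence the mean of $\log Y$ is at least $(S-5\varepsilon/8)N$, and $\log Y\ge(S-3\varepsilon/4)N$ except with exponentially small probability. ⋄
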